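\documentclass[a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P_\lambda}
\newcommand{\Hk}{\operatorname{H}^k}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\sh}[1]{\langle #1\rangle}
\title{Dirac-type theorems for Steiner systems in random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $k\ge3$, let $\sigma_k$ be the asymptotic minimum pair-degree which forces a $k$-uniform hypergraph with a divisible, nearly complete shadow to contain a decomposition of that shadow. We prove that this threshold transfers to random hypergraphs that are almost as sparse as possible. In particular, if $p\ge n^{2-k+\gamma}$ and $n$ satisfies the necessary divisibility conditions, then the random $k$-uniform hypergraph with edge probability $p$ typically has the property that every subgraph with minimum pair-degree at least $(\sigma_k+\gamma)p\binom{n-2}{k-2}$ contains a Steiner system $S(2,k,n)$. It follows that the threshold for the appearance of such a system is $n^{2-k+o(1)}$ for every $k$. For $k\ge4$, absorbers of bounded size are not available at these densities. We obtain a single global absorber instead, by showing that the family of all decomposable graphs is nearly invariant under adding edges which the hypergraph does not have.
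\end{abstract}

\section{Introduction}

Many theorems of extremal combinatorics remain true, in a relative form, inside a sparse random host. Write $\Hk(n,p)$ for the random $k$-uniform hypergraph ($k$-graph) on $n$ vertices with edge probability $p$. Conlon and Gowers~\cite{CG} and Schacht~\cite{Sch} showed that Tur\'an densities transfer to $\Hk(n,p)$ throughout the optimal range of $p$, whether or not their values are known. \emph{Dirac-type} theorems, in which a minimum degree condition forces a spanning structure, are harder to transfer. Lee and Sudakov~\cite{LS} did this for Dirac's theorem itself, and there are now results for various spanning graphs and hypergraph cycles (see for example \cite{ABKN,APP,AKLMS,PT}).

Our starting point is the work of Ferber and Kwan~\cite{FK} on perfect matchings. Let $\delta_d(H)$ be the least number of edges of a $k$-graph $H$ containing a set of $d$ vertices. They showed that the value of $\delta_d(H)/\binom{n-d}{k-d}$ needed to force a perfect matching converges to a limit $\mu_d(k)$. They then proved that for $p\ge\max\{n^{-k/2+\gamma},Cn^{2-k}\}$ and $k\mid n$, a.a.s.\footnote{That is, with probability tending to $1$ as $n\to\infty$.}\ every spanning subgraph $G'$ of $\Hk(n,p)$ with $\delta_d(G')\ge(\mu_d(k)+\gamma)p\binom{n-d}{k-d}$ has a perfect matching. As they explain, $n^{-k/2}$ is a barrier for the absorbing method, since it is the point at which absorbers of bounded size disappear.

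A perfect matching covers every vertex exactly once. In this paper we move up one dimension, to structures which cover every \emph{pair} exactly once. An $n$-vertex $k$-graph with this property is a \emph{Steiner system} $S(2,k,n)$. More generally, a \emph{decomposition} of a graph $J$ is a set of $k$-cliques of $J$ covering each edge exactly once. For one to exist, $J$ must be \emph{divisible}: its degrees must be multiples of $k-1$, and its number of edges a multiple of $\binom k2$. We call $n$ \emph{admissible} if $K_n$ is divisible. Wilson~\cite{Wil} proved that $S(2,k,n)$ exists for all large admissible $n$, and Keevash~\cite{Kee} extended this to designs of every strength.

The corresponding Dirac-type problem asks which dense $k$-graphs contain such structures. For example, Lee~\cite{Lee} proved that for large admissible $n$ every $3$-graph with $\delta_2\ge0.88n$ contains a Steiner triple system. We use the following threshold. The \emph{shadow} of a $k$-graph is the graph of pairs that lie in at least one of its edges.

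\begin{defn}\label{def:sigma}
For $k\ge3$, let $\sigma_k$ be the infimum of those $\sigma$ for which there is $\rho>0$ such that the following holds for all large $n$. If the shadow $J$ of an $n$-vertex $k$-graph $H$ is divisible and has minimum degree at least $(1-\rho)n$, and every pair of $J$ lies in at least $\sigma\binom{n-2}{k-2}$ edges of $H$, then $H$ contains a decomposition of $J$.
\end{defn}

We will not need the value of $\sigma_k$, only that $\sigma_k<1$. This follows from the decomposition theorem for supercomplexes of Glock, K\"uhn, Lo and Osthus~\cite{GKLO}, applied to the complex of those cliques of $J$ all of whose $k$-subsets are edges of $H$.

Before asking whether a random hypergraph contains a Steiner system resiliently, one has to know whether it contains one at all. For perfect matchings this was Shamir's problem, solved by Johansson, Kahn and Vu~\cite{JKV}. For Steiner systems every pair must lie in an edge, which requires $p=\Omega(n^{2-k}\log n)$, and this is expected to be the truth (see \cite{DKP,KKKMO}).

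\begin{conjecture}\label{conj}
For each $k\ge3$ there is $C$ such that if $n$ is admissible and $p\ge Cn^{2-k}\log n$, then a.a.s.\ $\Hk(n,p)$ contains an $S(2,k,n)$.
\end{conjecture}

For $k=3$, Sah, Sawhney and Simkin~\cite{SSS} found the correct exponent. After further work of Kang, Kelly, K\"uhn, Methuku and Osthus~\cite{KKKMO}, this case was settled by Jain and Pham~\cite{JP} and by Keevash~\cite{Kee2}. For general $k$, the best bound we are aware of is $p\ge n^{-(k-6)/2}$, due to Delcourt, Kelly and Postle~\cite{DKP}, whose exponent is about half of the conjectured one.

Our main result is that the Dirac threshold $\sigma_k$ transfers to random hypergraphs all the way down to the optimal exponent.

\begin{thm}\label{thm:main}
Fix $k\ge3$ and $\gamma>0$. There is $\rho>0$ such that for $p\ge n^{2-k+\gamma}$, a.a.s.\ $G\sim\Hk(n,p)$ has the following property. Let $G'$ be a spanning subgraph of $G$ whose shadow $J$ is divisible and has minimum degree at least $(1-\rho)n$. If every pair of $J$ lies in at least $(\sigma_k+\gamma)p\binom{n-2}{k-2}$ edges of $G'$, then $G'$ contains a decomposition of $J$.

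In particular, if $n$ is admissible, then a.a.s.\ every spanning subgraph $G'\subseteq G$ with $\delta_2(G')\ge(\sigma_k+\gamma)p\binom{n-2}{k-2}$ contains an $S(2,k,n)$.
\end{thm}

The case $p=1$ shows that the constant $\sigma_k$ in the first statement cannot be lowered. Since $\sigma_k<1$ we may take $G'=G$, which proves Conjecture~\ref{conj} up to a factor $n^{o(1)}$. We have not been able to remove this factor.

\begin{cor}
For every $k\ge3$, the threshold for $\Hk(n,p)$ to contain an $S(2,k,n)$, along admissible $n$, is $n^{2-k+o(1)}$.
\end{cor}

The edges of a Steiner system through a vertex form a perfect matching in its link. For $k\ge4$ and small $\gamma$, the links in Theorem~\ref{thm:main} can be far sparser than the barrier of~\cite{FK}, so we cannot use absorbers of bounded size. Our substitute is Lemma~\ref{lem:absorb}. It allows us to prescribe a sparse set of ``virtual'' edges and, outside a small set of vertices, to use them as though they belonged to $G'$. All the virtual edges share one large absorber. We prove that it exists by an entropy argument and an operator inequality, without learning anything about its decompositions.

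The paper is organised as follows. Section~\ref{sec:outline} is an outline. Section~\ref{sec:conc} lists the properties of random hypergraphs that we use, and Section~\ref{sec:almost} deals with almost-perfect packings. In Section~\ref{sec:absorption} we state the absorbing lemma and deduce Theorem~\ref{thm:main}. We prove the absorbing lemma in Section~\ref{sec:finding}, and finish with some questions in Section~\ref{sec:concl}.

\section{Outline of the proof of the main theorem}\label{sec:outline}

To avoid confusion with the edges of graphs, we refer to $k$-sets as \emph{blocks}. The blocks of $G'$ are \emph{real}.

\subsection{Covering down}

In iterative absorption~\cite{BKLO,GKLO}, one pushes the uncovered pairs into smaller and smaller sets $U_0\supseteq U_1\supseteq\cdots$. Each step uses an almost-perfect packing, followed by perfect matchings in links. Here the procedure stalls at a set of size $n^{1-c}$, because in much smaller sets most pairs lie in no real block. We continue with virtual blocks, placed in advance at a density which increases as the sets shrink. Eventually we reach a set so small that all its blocks can be virtual, and there we apply the definition of $\sigma_k$. The perfect matchings in links are found by a simpler version of the same argument, so we develop the tools for vertices and for pairs together.

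\subsection{Absorbing a typical graph}

Let $\cW$ be the family of all graphs that can be decomposed into real blocks. Almost-perfect packings show that $\cW$ has measure $e^{-o(n^2)}$ under a suitable product measure. Also, $\cW$ is closed under adding an edge-disjoint real block. The key point is that any family with these two properties is \emph{approximately} invariant under adding or removing a typical block of a dense model $\Gamma$ of $G'$. Indeed, the failure of closure is measured by an operator whose norm is controlled by the cut distance between $G'$ and $\Gamma$.

Following \cite{FK} and~\cite{GKLMO}, we use the Dirac threshold itself to find an absorber in $\Gamma$ for a typical bounded divisible graph $L$. Thus adding $L$ amounts to a bounded number of additions and removals of blocks of $\Gamma$, and at least half of the graphs $S\in\cW$ satisfy $S\cup L\in\cW$. These graphs again form a family that is \emph{exactly} closed, so errors do not accumulate and we can repeat the step $\Omega(n^2)$ times. We end with one graph $S$ that absorbs any subcollection of the chosen graphs $L$. This resembles Szemer\'edi's cube lemma~\cite{Sze}, except that each step halves the density instead of squaring it.

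\subsection{Absorbing a prescribed block}

A virtual block is not typical. We exchange it for a typical graph $L$ along a tree of real blocks. Since each pair lies in polynomially many blocks, a tree of bounded depth suffices; this is the main use of the factor $n^\gamma$. A tree moves the pairs of a block, but cannot get rid of its vertices. We therefore have to give up the virtual blocks at a small set of vertices which we do not control. To allow for this, we supply virtual blocks for many possible sequences $U_0\supseteq U_1\supseteq\cdots$, and choose the sequence afterwards. The general idea of designing a template first, and then realising its edges by absorbers, appears in the work of Montgomery~\cite{Mon}, and for designs in~\cite{DKP,SSS}.

\section{Concentration lemmas}\label{sec:conc}

Fix $t\in\{1,2\}$ and $k>t$, and put $h=\binom kt$. An \emph{atom} is a $t$-set of vertices. We write $\sh K$ for the set of $h$ atoms of a block $K$, and say that $K$ is \emph{inside} a set of atoms $J$ if $\sh K\subseteq J$. We identify a $k$-graph $H$ with its set of blocks, and write $H[J]$ for those inside $J$. A \emph{packing} $\cM$ is a set of blocks no two of which share an atom, and $\sh\cM$ is the set of atoms it covers. The sets $\sh\cM$ with $\cM\subseteq H$ are \emph{$H$-decomposable}. For $t=1$, \emph{divisible} means of size divisible by $k$. We write $\Delta(W)$ for the maximum degree of $W$ if $W$ is a set of pairs, and for $|W|$ if $W$ is a set of vertices. Let $\sigma=\mu_1(k)$ if $t=1$ and $\sigma=\sigma_k$ if $t=2$.

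Put $D=pn^{k-t}$. In all our lemmas we assume that
\[
n^\alpha\le D\le n^{1/10}
\]
for a fixed $\alpha>0$, that $0<\gamma\le1$, and that $n$ is large in terms of all constants. Constants may depend on $k$ and $\alpha$. An event holds \emph{w.o.p.}\ (with overwhelming probability) if it fails with probability $n^{-\omega(1)}$.

Given a colouring of the atoms, list the colours of the atoms of each block in lexicographic order. The blocks with a given list form a \emph{cell}. A set of blocks is \emph{simple} if it is a union of cells for some colouring with at most $\log n$ colours.

Let $W$ be a set of atoms or a set of vertices. In a $k$-graph $G$, we say that $W$ \emph{$c$-obstructs} an atom $e$ if at least $cD$ blocks of $G$ contain both $e$ and a member of $W$ that is not contained in $e$. Put $\kappa(c)=c/(21h)$.

\begin{defn}
An $n$-vertex $k$-graph $G$ is \emph{typical} (for $t$ and $p$) if the following hold.
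\begin{enumerate}
\item[(T1)] Every atom lies in at most $2D$ blocks, and every $(t+1)$-set in at most $\log n$ blocks.
\item[(T2)] For every simple $\Gamma$ and every set $F$ of atoms,
\[
\sum_{e\in F}\deg_{G\cap\Gamma}(e)\le p\sum_{e\in F}\deg_\Gamma(e)+pn^k/\log n.
\]
\item[(T3)] If $c\ge1/\log n$ and $\Delta(W)\le\kappa(c)n$, then $W$ $c$-obstructs at most $|W|D^{-1/2}$ atoms.
\item[(T4)] If $t=2$, then the link of each vertex $v$ is a typical $(k-1)$-graph for $t=1$ and the same $p$. Moreover, for each pair $e\not\ni v$, at most $\log n$ blocks $K\in G$ with $e\subseteq K\not\ni v$ are such that some pair in $K\setminus e$ lies in a block of $G$ with $v$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:typical}
W.o.p.\ $\Hk(n,p)$ is typical.
\end{lem}
\begin{proof}
A binomial variable of mean at most $n^{-1/2}$ is w.o.p.\ at most $\log n$. Together with the Chernoff bound, this gives (T1). In (T2) there are $\exp(O(n^t\log\log n))$ choices of $\Gamma$ and $F$, and each fails with probability $\exp(-\Omega(Dn^t/\log^2n))$.

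For (T3) we may round $c$ up so that $cD$ is an integer, which leaves polynomially many relevant values. If $W$ obstructs $m>|W|D^{-1/2}$ given atoms, then $G$ contains at least $mcD/h$ blocks from a set of at most $3\kappa(c)mn^{k-t}$ possible ones. This is at least seven times the mean, so it has probability at most $e^{-mcD/h}$ by \cite[Corollary~2.4]{JLR}. For each $m\ge1$ there are only $\exp(O(m\sqrt D\log n))$ choices for $W$ and the atoms.

The first part of (T4) follows from the case $t=1$. For the second, expose the blocks containing $v$. W.o.p.\ they cover $O(Dn)$ pairs, and then the number of blocks $K$ in question is binomial with mean $O(D^2/n)\le n^{-1/2}$.
\end{proof}

From now on, in every lemma, $G$ is a typical $n$-vertex $k$-graph. We use two further concentration facts.

\begin{enumerate}
\item[(C1)] Fix an atom $e$, and make an independent random choice for each other atom (or for each vertex outside $e$). Give each block of $G$ through $e$ a weight in $[0,1]$ depending only on the choices within it. Then w.o.p.\ the total weight is within $\sqrt D\log^2n$ of its mean.
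\item[(C2)] Let $X_1,X_2,\dots\in[0,a]$ be revealed in turn, and suppose that the sum of their conditional expectations given the past is always at most $m$. Then w.o.p.\ $\sum_iX_i\le2m+a\log^2n$.
\end{enumerate}

The first is McDiarmid's inequality: by (T1), the squared effects of the choices sum to $O(D\log n)$. It also applies to boundedly many disjoint random vertex sets of prescribed sizes, since prescribing the sizes is conditioning on an event of polynomial probability. The second follows from Markov's inequality and the bound $e^x\le1+2x$ on $[0,1]$.

Property (T3) lets us cover any sparse set of atoms using a reserve.

\begin{lem}\label{lem:cover}
For every $c>0$ there is $\eta>0$ such that the following holds. Let $H\subseteq G$, and let $T,X$ be disjoint sets of atoms with $\Delta(T)\le\eta n$. Suppose that each $e\in T$ lies in at least $cD$ blocks of $H$ whose other atoms are in $X$. Then some packing of such blocks covers $T$.
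\end{lem}
\begin{proof}
We use the theorem of Aharoni and Haxell~\cite{AH}: families of $(h-1)$-sets indexed by $T$ have pairwise disjoint representatives if, for each $I\subseteq T$, the union of the families indexed by $I$ contains more than $(h-1)(|I|-1)$ disjoint sets. So it suffices to show that for nonempty $I\subseteq T$ and $W\subseteq X$ with $|W|\le h^2|I|$, one of the given blocks through an atom of $I$ has no atom in $W$. For $t=1$ this is immediate from (T3).

For $t=2$, put $\kappa=\kappa(c/2)$, and let $B$ be the set of vertices of degree more than $\kappa n$ in $W$. Then $|B|\le2h^2|I|/(\kappa n)$. For small $\eta$ we have $|B|\le\kappa n$, and at most $\eta n|B|\le|I|/2$ pairs of $I$ meet $B$. By (T3), only $o(|I|)$ pairs are $(c/2)$-obstructed by $B$ or by the set of pairs of $W$ that miss $B$. Any remaining pair of $I$ has a block as required.
\end{proof}

\section{Almost-perfect packings}\label{sec:almost}

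We begin with a statement about dense hypergraphs, which will give both almost-perfect packings and absorbers. It uses the sampling argument of \cite[Lemma~3.4]{FK}. For a set $L$ of atoms, $V(L)$ denotes their union.

\begin{lem}\label{lem:dense}
For every $\gamma$ there is $\rho(\gamma)>0$ such that for all $M$ and $\eta>0$ there are $Q$ and $\eps>0$ with the following property. Let $U$ be a set of large size $m$, and let $F\subseteq J\subseteq\binom Ut$ satisfy $\Delta(\binom Ut\setminus J)\le\rho(\gamma)m$ and $|F|\le\eps m^t$. Let $\Gamma$ be a set of blocks inside $J$ in which each atom of $J\setminus F$ has degree at least $(\sigma+\gamma/4)\binom m{k-t}$. Let $L\subseteq J\setminus F$ be divisible with $|L|\le M$, and if $t=2$ suppose that its vertices have degree at most $\eps m$ in $F$.

Let $W$ be a random $Q$-subset of $U\setminus V(L)$. With probability at least $1-\eta$, there is a set $A\subseteq J\setminus(F\cup L)$ of atoms in $W\cup V(L)$ such that $A$ and $A\cup L$ are both $\Gamma$-decomposable, and $A$ contains all but at most $\eta\binom Qt$ of the atoms of $J$ in $W$.
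\end{lem}
\begin{proof}
Write $\rho=\rho(\gamma)$, $W^+=W\cup V(L)$ and $q=|W^+|$. Let $A_0$ be the set of atoms of $J$ that lie in $W^+$ and meet $W$. Take $Q$ large and then $\eps$ small. With probability at least $1-\eta$, the following hold: $A_0\cap F=\emptyset$; $\Delta(\binom{W^+}t\setminus A_0)\le3\rho q$; and each atom of $A_0\cup L$ lies in at least $(\sigma+\gamma/8)\binom q{k-t}$ blocks of $\Gamma$ within $W^+$. Indeed, the first statement fails with probability $O_Q(\eps)$. The others consist of $O(q^t)$ events, each failing with probability $e^{-\Omega(Q)}$ by the bounded differences inequality for random subsets.

We claim that there is $N\subseteq A_0$ with $\Delta(N)\le2k^2$ such that $A=A_0\setminus N$ is divisible. This is clear for $t=1$. For $t=2$ put $s=k(k-1)$, and choose $r_v\in[s,2s)$ congruent to $\deg_{A_0}(v)$ modulo $s$. Then $\sum_vr_v$ is even. Let $N\subseteq A_0$ be as large as possible subject to $\deg_N(v)\le r_v$ for all $v$. Vertices with strict inequality span no pair of $A_0\setminus N$, so there are at most $4\rho q$ of them, and $|N|\ge sq/4$. If there is such a vertex, then by parity there are two, $u$ and $u'$, where we allow $u=u'$ if $\deg_N(u)\le r_u-2$. For small $\rho$, some $xy\in N$ disjoint from $\{u,u'\}$ has $ux,u'y\in A_0\setminus N$. Replacing $xy$ by these two pairs contradicts maximality. So all degrees in $A$ are multiples of $s$, and $A$ is divisible.

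Each atom of $A$ lies in at least $(\sigma+\gamma/10)\binom q{k-t}$ blocks of $\Gamma[A]$, since only $O_M(q^{k-t-1})$ blocks through it in $W^+$ contain another atom that belongs to $N$ or lies in $V(L)$. The same holds for $A\cup L$. If $\rho$ is small in terms of $\gamma$, both sets are $\Gamma$-decomposable by the definition of $\sigma$.
\end{proof}

\begin{defn}
A \emph{$(\beta,\gamma)$-instance} is a triple $(U,J,H)$, where $U\subseteq V(G)$ has size at least $\beta n$, the set $J\subseteq\binom Ut$ satisfies $\Delta(\binom Ut\setminus J)\le\rho(\gamma)|U|$, and $H\subseteq G[J]$ is such that all but at most $n^t/\log n$ atoms of $J$ have degree at least $(\sigma+\gamma)p\binom{|U|}{k-t}$ in $H$. It is \emph{full} if there are no exceptional atoms.
\end{defn}

\begin{lem}\label{lem:inherit}
Let $(U,J,H)$ be a $(\beta,\gamma)$-instance, let $\tau>0$ be fixed, and let $\Gamma$ be simple with $|H\setminus\Gamma|\le\tau pn^k$. Then all but $O_{\beta,\gamma}(\tau n^t)$ atoms of $J$ have degree at least $(\sigma+\gamma/2)\binom{|U|}{k-t}$ in $\Gamma$.
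\end{lem}
\begin{proof}
Let $F$ be the set of non-exceptional atoms of $J$ with smaller degree in $\Gamma$. Summing their degrees in $H$ and using (T2) gives $(\gamma/2)p\binom{|U|}{k-t}|F|\le h\tau pn^k+pn^k/\log n$.
\end{proof}

For a weighting $x$ of blocks, the \emph{load} of an atom is the total weight of the blocks containing it. A \emph{fractional packing} is a nonnegative weighting in which all loads are at most $1$.

\begin{lem}\label{lem:frac}
For all $\beta,\gamma,\eta>0$ there is $C$ such that every $(\beta,\gamma)$-instance $(U,J,H)$ has a fractional packing $x:H\to[0,C/D]$ whose loads sum to at least $|J|-\eta n^t$.
\end{lem}
\begin{proof}
Put $\eta'=\eta/4$ and write $y(K)=\sum_{e\in\sh K}y(e)$. By linear programming duality, the largest possible total weight of $x$ equals
\[
\sum_{e\in J}y(e)+\frac CD\sum_{K\in H}\max\{0,1-y(K)\}
\]
for some $y:J\to[0,1]$. This quantity is at most $n^t$, so at most $pn^k/(C\eta')$ blocks of $H$ have $y(K)<1-\eta'$. Round $y$ up to multiples of $\eta'/h$ to obtain $y'$, and let $\Gamma$ be the set of all blocks inside $J$ with $y'(K)\ge1-\eta'$. This set is simple. So for large $C$, Lemma~\ref{lem:inherit} allows us to apply Lemma~\ref{lem:dense} to $\Gamma$, with $\eta'$ and $L=\emptyset$.

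Whenever the set $A$ of that lemma exists, the sum of $y'$ over the atoms of $J$ in $W$ is at least $(1-\eta')|A|/h$. Averaging over $W$ gives $h\sum_{e\in J}y'(e)\ge|J|-3\eta'n^t$. Hence $h\sum_{e\in J}y(e)\ge|J|-\eta n^t$, as required.
\end{proof}

To round fractional packings we use a special case of a theorem of Ehard, Glock and Joos~\cite[Theorem~1.2]{EGJ}.

\begin{thm}\label{thm:EGJ}
For each $h\ge2$ there is $\eps>0$ such that the following holds for large $d$. Consider an $h$-graph with maximum degree at most $d$, maximum pair-degree at most $\sqrt d$ and at most $\exp(d^\eps)$ edges, together with at most $\exp(d^\eps)$ sets of edges, each of size at least $d^2$. Then some matching contains $(1\pm d^{-\eps})|\mathcal E|/d$ edges from each of these sets $\mathcal E$.
\end{thm}

\begin{cor}\label{cor:round}
Fix $C$, let $H\subseteq G$, and let $x:H\to[0,C/D]$ be a fractional packing. Then there is a packing $\cM\subseteq H$ with $|\cM|\ge\sum_Kx(K)-o(n^t)$. If $t=2$, we may also ensure that each vertex $v$ lies in at least $\sum_{K\ni v}x(K)-o(n)$ blocks of $\cM$.
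\end{cor}
\begin{proof}
Keep each block $K$ independently with probability $x(K)\sqrt D$, and regard it as the $h$-set $\sh K$. W.o.p.\ the resulting $h$-graph has maximum degree at most $d=(1+o(1))\sqrt D$, and its pair-degrees are at most $\log n$. Apply Theorem~\ref{thm:EGJ} to the set of all kept blocks and, if $t=2$, to the set of kept blocks at each vertex. The sizes of these sets are given by the Chernoff bound. For sets of size less than $d^2$ there is nothing to prove, as $d=o(n)$.
\end{proof}

\section{Sparse absorption}\label{sec:absorption}

Here is our absorbing lemma. The blocks of $\cV$ are the virtual blocks; they need not belong to $G$, and they may overlap.

\begin{lem}\label{lem:absorb}
For every $\gamma$ there is $\rho_1(\gamma)>0$ such that for all $\beta,\delta>0$ there is $\xi>0$ with the following property. Let $U\subseteq V(G)$ have size at least $\beta n$, let $H\subseteq G[U]$, let $E_0\subseteq\binom Ut$ satisfy $\Delta(E_0)\le\rho_1(\gamma)|U|$, and let $\cV$ be a set of blocks inside $E_0$. Suppose that:
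\begin{enumerate}
\item[(a)] every atom in $U$ that lies outside $E_0$ or in a block of $\cV$ belongs to at least $(\sigma+\gamma)p\binom{|U|}{k-t}$ blocks of $H$ whose other atoms are outside $E_0$;
\item[(b)] $|\cV|\le\xi n^t$, and for each $f\in\binom Ut\setminus E_0$ there are at most $\xi D$ pairs $(K,K')\in G\times\cV$ such that $f\subseteq K$ and $K$ shares an atom with $K'$.
\end{enumerate}
Then there are a set $A\subseteq\binom Ut\setminus E_0$ with $|A|\le\delta n^t$ and a set $B$ of at most $\delta n$ vertices, with $B=\emptyset$ if $t=1$, such that $A\cup\sh\cM$ is $H$-decomposable for every packing $\cM\subseteq\cV$ that avoids $B$.
\end{lem}

We postpone the proof to Section~\ref{sec:finding}, and first use the lemma to prove Theorem~\ref{thm:main}.

\subsection{Perfect matchings in links}

\begin{lem}\label{lem:pm}
Let $t=1$, and fix $\beta,\gamma>0$. Let $U\subseteq V(G)$ satisfy $|U|\ge\beta n$ and $k\mid|U|$. Then every $H\subseteq G[U]$ in which each vertex of $U$ has degree at least $(\sigma+\gamma)p\binom{|U|}{k-1}$ has a perfect matching.
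\end{lem}
\begin{proof}
Take $\delta$ small in terms of $\beta$ and $\gamma$, let $\xi$ be given by Lemma~\ref{lem:absorb} for $\gamma/2$, and take $\zeta$ much smaller than both. Choose random distinct vertices $v_1,\dots,v_{2m}\in U$, where $m=\lfloor\zeta n\rfloor$. Let $E_0$ be the set of these vertices, and $X$ the set of those with even index. Let $\cV$ consist of all $k$-sets contained in $2k$ consecutive terms of the sequence, so that $\cV$ has bounded degrees.

By (C1) we may assume that each vertex of $U$ lies in $O(\zeta D/\beta)$ blocks of $G$ containing another vertex of $E_0$, and in at least $cD$ blocks of $H$ whose other vertices are in $X$, for a constant $c>0$. Thus Lemma~\ref{lem:absorb} applies and gives a set $A$.

Put $U'=U\setminus(A\cup E_0)$. By (T3) applied to $A\cup E_0$, the triple $(U',U',H[U'])$ is a $(\beta/2,\gamma/2)$-instance. By Lemma~\ref{lem:frac} and Corollary~\ref{cor:round}, $H[U']$ has a matching that misses at most $\eta n$ vertices, where $\eta$ is as in Lemma~\ref{lem:cover}. That lemma covers these vertices using vertices of $X$.

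What remains is $A$, whose size is a multiple of $k$, and a subset of $E_0$ containing all terms of odd index. Cutting this subset into consecutive groups of $k$ gives a perfect matching of it in $\cV$. The defining property of $A$ completes the proof.
\end{proof}

For $k\ge3$ we have
\begin{equation}\label{eq:sigma}
\sigma_k\ge\mu_1(k-1).
\end{equation}
To see this, let $n$ be large and admissible. Take all blocks avoiding a vertex $v$, and let the link of $v$ be a $(k-1)$-graph with no perfect matching and the largest possible minimum degree. This $k$-graph contains no Steiner system. By \eqref{eq:sigma} and (T4), when $t=2$ we may apply Lemma~\ref{lem:pm} in the link of any vertex, with $\sigma_k$ in place of $\mu_1(k-1)$.

\subsection{Covering down}

In this subsection $t=2$. We first use the links to control the uncovered pairs at every vertex.

\begin{lem}\label{lem:maxdeg}
Fix $\beta,\gamma,\eta>0$. Every full $(\beta,\gamma)$-instance $(U,J,H)$ has a packing $\cM\subseteq H$ with $\Delta(J\setminus\sh\cM)\le\eta n$.
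\end{lem}
\begin{proof}
It suffices to obtain the bound $O(\eta n)$, with the implied constant depending only on $k$. Consider the link of a vertex $v$ in $H$, on the vertex set $N_J(v)$. Delete at most $k-2$ vertices for divisibility, and repeatedly remove perfect matchings using Lemma~\ref{lem:pm}. This gives at least $cD$ edge-disjoint matchings, for a constant $c=c(\beta,\gamma)>0$. Their average is a weighting $x_v$ of the blocks at $v$, with weights at most $1/(cD)$.

Put $\kappa=\min\{\eta,\kappa(c\eta)\}$. Let $x$ be given by Lemma~\ref{lem:frac} with $\kappa\eta/2$ in place of $\eta$. Let $B$ be the set of vertices $v$ for which the loads of the pairs at $v$ sum to less than $\deg_J(v)-\eta n$. Then $|B|\le\kappa n$. Define $x'(K)=x(K)$ if $K\cap B=\emptyset$, define $x'(K)=x_v(K)$ if $K\cap B=\{v\}$, and let $x'(K)=0$ otherwise.

Under either $x$ or $x_v$, the blocks containing $v$ and another vertex of $B$ have total weight at most $|B|$. So under $x'$, the loads at each vertex $v$ sum to at least $\deg_J(v)-O(\eta n)$. Pairs meeting $B$ have load at most $1$. Other pairs have load at most $1+\eta$, unless they are $c\eta$-obstructed by $B$. By (T3) and (T1), there are $o(n)$ such pairs, each of bounded load. Give weight zero to all blocks through them, which removes total weight $o(n)$. Finally, divide by $1+\eta$ and apply Corollary~\ref{cor:round}.
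\end{proof}

The next lemma is a sparse version of the cover-down step in~\cite{BKLO,GKLO}.

\begin{lem}\label{lem:down}
For every $\gamma$ there is $\rho_2(\gamma)>0$ such that the following holds for every $\beta>0$ and every sufficiently small fixed $\theta>0$. Let $Y\subseteq U'\subseteq U\subseteq V(G)$ satisfy $|Y|\ge\beta n$ and $|U'|\le\rho_2(\gamma)|U|$. Let $J$ be a divisible graph on $U$ with $\Delta(\binom U2\setminus J)\le\rho_2(\gamma)|U|$, in which every vertex has at least $|Y|/2$ neighbours in $Y$. Let $H\subseteq G[J]$. For both $X=U\setminus U'$ and $X=Y$, suppose that every pair of $J$ lies in at least $(\sigma+\gamma)p\binom{|X|}{k-2}$ blocks of $H$ whose other vertices are in $X$.

Let $R$ contain each pair of $J$ that meets $Y$ independently with probability $\theta$. Then a.a.s.\ there is a packing $\cM\subseteq H$ such that
\[
J[U']\setminus\Big(R\cup\binom Y2\Big)\subseteq J\setminus\sh\cM\subseteq J[U'].
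\]
\end{lem}
\begin{proof}
Let $R'$ contain each pair of $R$ independently with probability $\theta$. Put $J_0=J\setminus(J[U']\cup R)$ and $D'=\theta^{k-2}p\binom{|Y|}{k-2}$. For $v\in U\setminus U'$, call a block of $H$ \emph{eligible} for $v$ if it consists of $v$ and $k-1$ vertices of $N_R(v)\subseteq Y$, no two of which form a pair of $R$. By (C1) and the Chernoff bound, the following hold w.o.p.\ when $\rho_2$ and $\theta$ are small.
\begin{enumerate}
\item[(i)] $(U,J_0,H[J_0])$ is a full $(\beta,\gamma/2)$-instance.
\item[(ii)] Every pair of $J_0$ lies in at least $cD$ blocks of $H$ whose other pairs are in $R'$, for a constant $c>0$.
\item[(iii)] For $v\in U\setminus U'$ we have $\theta|Y|/4\le\deg_{R\setminus R'}(v)\le\deg_R(v)\le(1+o(1))\theta|Y|$.
\item[(iv)] For $v\in U\setminus U'$ and $u\in N_R(v)$, at most $3\theta^{k-2}D$ blocks eligible for $v$ contain $u$. At least $(\sigma+3\gamma/4)D'$ of them have their other $k-2$ vertices in $N_{R\setminus R'}(v)$.
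\item[(v)] Each pair in $Y$ lies in at most $3\theta^{k-1}D$ eligible blocks altogether.
\end{enumerate}
By (i), (ii) and Lemmas~\ref{lem:maxdeg} and~\ref{lem:cover}, there is a packing which covers $J_0$ and otherwise uses only pairs of $R'$. For $v\in U\setminus U'$, let $N_v$ be the set of its neighbours along uncovered pairs. Then $N_{R\setminus R'}(v)\subseteq N_v\subseteq N_R(v)$, and $|N_v|$ is a multiple of $k-1$.

We treat these vertices $v$ in turn, covering the remaining pairs at $v$ by eligible blocks. Call an eligible block \emph{spoiled} if it shares a pair in $Y$ with a block chosen for an earlier vertex. We stop if some $vu$ as in (iv) lies in more than $\gamma D'/4$ spoiled blocks. Until then, the unspoiled eligible blocks within $N_v\cup\{v\}$ form a link on $N_v$ with minimum degree at least $(\sigma+\gamma/2)D'$. By (iii) and Lemma~\ref{lem:pm}, it has at least $\gamma D'/4$ edge-disjoint perfect matchings. We choose one of them uniformly at random.

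It remains to show that the process is unlikely to stop. By (v), the conditional probabilities of using a given pair in $Y$ sum to at most $12\theta^{k-1}D/(\gamma D')=O_{\beta,\gamma}(\theta)$. So, by (iv), the conditional expectations of the increments of the number of spoiled blocks through $vu$ sum to $O_{\beta,\gamma}(\theta D')$, which is at most $\gamma D'/10$. Each increment is $O(\log n)$. Indeed, the matching for another vertex uses at most $k-2$ pairs in $Y$ that contain $u$, to which (T1) applies, and the pairs not containing $u$ are handled by (T4). Now apply (C2) and a union bound.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Here $t=2$. It suffices to prove the following: for every $\gamma>0$ with $\sigma+2\gamma<1$ there is $\rho>0$ such that the conclusion holds when $p=n^{2-k+\alpha}$, for any fixed $0<\alpha\le1/20$. Indeed, for larger $p$ we may sparsify $G$ randomly to this density. By the Chernoff bound, any one counterexample $G'$ then a.a.s.\ gives a counterexample with $\gamma/2$ in place of $\gamma$.

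Let $b$ be a large integer, depending on $k$ and $\gamma$, and put $\rho=1/b$ and $\alpha'=\alpha/(5k)$. We apply the preceding lemmas with $\alpha'$ in place of $\alpha$. Let $\theta\le1/b$ be suitable for Lemma~\ref{lem:down} with $\gamma/2$ and $\beta=1/(4b^2)$. Later we choose constants $q$, $c$ and $\delta$, in that order.

\medskip\noindent\emph{Placing the virtual blocks.} Split $V=V(G)$ at random into $b$ nearly equal parts, split each of these in the same way, and so on. This gives a tree of \emph{parts}, with $V$ at depth $0$. Let $r_0$ be least with $b^{r_0}\ge n^{2\alpha'}$, let $r$ be least with $n/b^r\le n^{\alpha'/k}$, and continue to depth $r+1$.

For a part $P$ of depth less than $r_0$, put $p_P=p$, $G_P=G[P]$ and $H_P=G'[P]$. For a part of depth in $[r_0,r)$, let $G_P$ be a new independent random $k$-graph on $P$ with edge probability $p_P=|P|^{2-k+\alpha'}$, and put $H_P=G_P[J]$. In both cases $D_P=p_P|P|^{k-2}$ lies between $|P|^{\alpha'}$ and $|P|^{1/10}$. For a part of depth $r$, let $H_P$ consist of all $k$-cliques of $J[P]$.

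Over the joint choice of $G$, the partition and the new $k$-graphs, the following hold w.o.p., by Lemma~\ref{lem:typical} and the Chernoff bound.
\begin{enumerate}
\item[(1)] Every $G_P$ is typical.
\item[(2)] If a pair $f$ is not contained in a part of depth $r_0$, then $O(Dn^{-2\alpha'})$ blocks of $G$ contain both $f$ and a pair within such a part.
\end{enumerate}
So a.a.s.\ $G$ is typical and is such that (1) and (2) hold with conditional probability $1-o(1)$. Fix such a $G$, and let $G'$ and $J$ be as in the theorem. Only now make the other random choices. We may assume that (1) and (2) hold, as well as the following.
\begin{enumerate}
\item[(3)] Each vertex has at most $2\rho|P|$ non-neighbours in $J$ in each part $P$.
\item[(4)] Let $P$ have depth less than $r$, and let $X$ be a nonempty union of its grandchildren. Then every pair of $J[P]$ lies in at least $(\sigma+0.9\gamma)p_P\binom{|X|}{k-2}$ blocks of $H_P$ whose other vertices are in $X$.
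\end{enumerate}
For depth less than $r_0$, (4) follows from (C1), since the mean is $\Omega(D^{3/5})$. For greater depth it follows from (3), the assumption $\sigma+2\gamma<1$ and the Chernoff bound.

Put $P_0=V$. Fix distinct children $P_1,P_1'$ of $P_0$, and distinct children $P_2,P_2'$ of $P_1$. Let $\cV$ be the union of the $H_P$ over all parts $P\subseteq P_2$ of depth in $[r_0,r]$. We apply Lemma~\ref{lem:absorb}, with $\gamma/2$, to the set $Z=P_2\cup P_1'$ and the $k$-graph $G'[Z]$. We take $E_0$ to consist of the pairs in $P_2$, together with the pairs in $Z$ that are not in $J$.

By (3) we have $\Delta(E_0)=O(|Z|/b)$. Condition (a) follows from (4) with $P=V$ and $X=P_1'$. Each pair lies in $O(n^{\alpha'}\log n)$ blocks of $\cV$, and in none unless it is within a part of depth $r_0$. So $|\cV|=o(n^2)$, and (b) follows from (2). We obtain a graph $A\subseteq J[Z]$ and a set $B$ of at most $\delta n$ vertices. Note that $A$ is divisible and has no pair within $P_1$.

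\medskip\noindent\emph{Avoiding the set $B$.} Deleting $B$ might destroy all the blocks through a few pairs, so these pairs must be removed earlier. For $W\subseteq V$, let $\partial W$ be the union of all pairs that are $c$-obstructed by $W\cap P$ in some $G_P$ with $|W\cap P|\le\kappa(c)|P|$. Summing (T3) over the parts of each depth gives
\[
|\partial W|\le2r|W|\max_PD_P^{-1/2}\le n^{-1/q}|W|,
\]
for an integer $q$ depending only on $k$ and $\alpha$. Choose $c$ so small that $qcD_P\le0.1\gamma p_P\binom{|X|}{k-2}$ for all $P$ and $X$ in (4). Choose $\delta$ so that $3b^2\delta\le\min\{\kappa(c),1/(4b^2)\}$.

Put $W_0=B$ and $W_{j+1}=\partial W_j$. Then $W_j=\emptyset$ for $j\ge q$, and $W=\bigcup_jW_j$ has size at most $2\delta n$. For $2\le i\le r$, let $P_{i+1}$ be a child of $P_i$ in which $W$ has least density, and let $P_{i+1}'$ be any other child. Then $|W\cap P_i|\le3b^2\delta|P_i|$ for all $i$. For $0\le i\le r$ define
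\[
U_i=P_i\setminus\bigcup_{j\ge\max\{0,q-i\}}W_j.
\]
These sets are nested, $U_0=V$, and $U_i\cap B=\emptyset$ for $i\ge q$. Put $Y_0=Z$, and $Y_i=U_i\cap P_{i+1}'$ for $1\le i\le r$.

Let $i<r$ and $e\in J[U_i]$. For each $j\ge\max\{0,q-i-1\}$, the pair $e$ misses $W_{j+1}$, so it is not $c$-obstructed by $W_j\cap P_i$ in $G_{P_i}$. These $W_j$ include all the sets removed in forming $U_i$ and $U_{i+1}$. Hence (4) gives the following.
\begin{enumerate}
\item[(5)] Let $(X,X')$ be either $(P_i\setminus(P_{i+1}\cup P_{i+1}'),\,U_i)$ or $(P_{i+2}',\,U_{i+1})$. Then each $e\in J[U_i]$ lies in at least $(\sigma+0.8\gamma)p_{P_i}\binom{|X|}{k-2}$ blocks of $H_{P_i}$ whose other vertices are in $X\cap X'$.
\end{enumerate}
Both choices of $X$ are disjoint from $Y_i$.

\medskip\noindent\emph{Covering down.} Start with $J_0=J\setminus A$ and $R_0=\emptyset$. We construct divisible graphs $J_i$ with
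\[
J[U_i]\setminus\Big(R_i\cup\binom{Y_i}2\Big)\subseteq J_i\subseteq J[U_i].
\]
Here $R_i$ will be a set of pairs meeting $Y_i$, with maximum degree at most $2\theta|U_i|$. For $i<r$ we also require that each vertex has at most $2\theta|Y_{i+1}|$ neighbours in $Y_{i+1}$ in the graph $R_i$, and that in each collection of blocks in (5), at most a $2h\theta$-fraction contain a pair of $R_i$ other than $e$.

Suppose that we have $J_i$, where $i<r$. Then $J_i[U_{i+1}]=J[U_{i+1}]$, and the complement of $J_i$ in $U_i$ has maximum degree $O(|U_i|/b)$. By (3), (5) and the properties of $R_i$, Lemma~\ref{lem:down} applies in $G_{P_i}$, with $\gamma/2$, to the sets $Y_{i+1}\subseteq U_{i+1}\subseteq U_i$, the graph $J_i$ and the $k$-graph $H_{P_i}[J_i]$. By (C1) and the Chernoff bound, its random graph $R$ w.o.p.\ has the properties required of $R_{i+1}$. So we obtain $R_{i+1}$ and a packing $\cM_i\subseteq H_{P_i}$ for which $J_{i+1}=J_i\setminus\sh{\cM_i}$ is as required.

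Finally, $J_r$ is divisible and its complement in $U_r$ has maximum degree $O(|U_r|/b)$. As $\sigma<1$ and $b$ is large, Definition~\ref{def:sigma} gives a decomposition $\cM_r\subseteq H_{P_r}$ of $J_r$.

The packings $\cM_0,\dots,\cM_r$ together decompose $J\setminus A$. Those with $i<r_0$ lie in $G'$. The others form a packing $\cM\subseteq\cV$, which avoids $B$ because $r_0\ge q$. By Lemma~\ref{lem:absorb}, $A\cup\sh\cM$ is $G'$-decomposable, and hence so is $J$.
\end{proof}

\section{Finding absorbers}\label{sec:finding}

It remains to prove Lemma~\ref{lem:absorb}, for both values of $t$. Let $(U,J,H)$ be an instance. Write $\PP$ for the law of a random subset of $J$ containing each atom independently with probability $\lambda$. For $E\subseteq J$, a family $\cW$ of subsets of $J\setminus E$ is \emph{$E$-closed} if $S\cup\sh K\in\cW$ whenever $S\in\cW$ and $K\in H[J\setminus(E\cup S)]$. For $L\subseteq J\setminus E$ put
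\[
\cW_L=\{S\in\cW:\ S\cap L=\emptyset\text{ and }S\cup L\in\cW\}.
\]
If $\cW$ is $E$-closed, then $\cW_L$ is $(E\cup L)$-closed. The heart of the argument is that $\cW_L$ is usually not much smaller than $\cW$.

\begin{lem}\label{lem:half}
For all $\beta,\gamma,M$ and all sufficiently small $\eps>0$, there are $\lambda\in(0,\eps]$ and $\xi_0\in(0,\lambda/4)$ such that the following holds. Let $(U,J,H)$ be a $(\beta,\gamma)$-instance, let $E\subseteq J$ satisfy $|E|\le\xi_0n^t$, and let $\cW$ be $E$-closed with $\PP(\cW)\ge e^{-\xi_0n^t}$. Then there is a set $F$ with $E\subseteq F\subseteq J$ and $|F|\le\eps n^t$ such that
\[
\PP(\cW_L)\ge\PP(\cW)/2
\]
for every divisible $L\subseteq J\setminus F$ with $|L|\le M$ whose vertices, if $t=2$, have degree at most $\sqrt\eps n$ in $F$.
\end{lem}

We prove this in Sections~\ref{sub:model} and~\ref{sub:closed}, after deducing the absorbing lemma from it.

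\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Put each atom of $\binom Ut\setminus E_0$ into a set $Y$ with probability $\rho_1=\rho_1(\gamma)$, and otherwise into a set $J$. If $\rho_1$ is small, then by (C1) we may assume that $(U,J,H[J])$ is a $(\beta,\gamma/2)$-instance. We may also assume that, for a constant $c>0$, each atom mentioned in (a) lies in at least $cD$ blocks of $H$ whose other atoms are in $Y$, and in at least $cD$ whose other atoms are in $J$.

Fix an even integer $q>2t/\alpha$, and put $M=h^{q+1}$. Take $\eps$ small in terms of these constants and $\delta$. Let $\lambda$ and $\xi_0$ be given by Lemma~\ref{lem:half} for $\gamma/2$, and take $\xi$ much smaller than $\xi_0$.

\begin{claim}
The family $\cW_0$ of $H$-decomposable subsets of $J$ satisfies $\PP(\cW_0)\ge e^{-\xi_0n^t/2}$.
\end{claim}
\begin{proof}
Let $\eta$ be small, and let $x$ be given by Lemma~\ref{lem:frac}. For $S\sim\PP$, restrict $x$ to the blocks inside $S$ and multiply it by $\lambda^{1-h}$. By (C1), w.o.p.\ this changes the load of each atom of $S$ by $o(1)$. So by Corollary~\ref{cor:round}, w.o.p.\ $S$ has a subset $S'\in\cW_0$ with $|S\setminus S'|\le2\eta n^t$. As $\lambda\le1/2$, we have $\PP(S)\le\PP(S')$. Therefore $1/2\le\PP(\cW_0)\sum_{j\le2\eta n^t}\binom{n^t}j$, which gives the claim.
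\end{proof}

The next claim will guide a tree of blocks away from the set $F$ in Lemma~\ref{lem:half}.

\begin{claim}
Let $F$ be a set of at most $\eps n^t$ atoms. There is a set $B(F)$ of at most $\delta n$ vertices, empty if $t=1$, and for $0\le j\le q$ there is a set of \emph{$j$-good} atoms, such that:
\begin{enumerate}
\item[(i)] the $0$-good atoms are outside $F$, and if $t=2$ their vertices have degree at most $\sqrt\eps n$ in $F$;
\item[(ii)] every atom disjoint from $B(F)$ is $q$-good;
\item[(iii)] if $e$ is $(j+1)$-good, then in all but at most $cD/4$ of the blocks of $G$ through $e$, every other atom is $j$-good.
\end{enumerate}
\end{claim}
\begin{proof}
Here ``obstruct'' means $(c/8)$-obstruct. If $t=2$, each vertex set $B$ of size at most $\kappa(c/8)n/3$ has a superset of size at most $3|B|$ which obstructs no pair disjoint from it. To find one, keep adding both vertices of such a pair. For nonempty $B$ this cannot happen $|B|$ times, as a set of size $3|B|$ would then obstruct $|B|$ pairs, contrary to (T3). Call the result a \emph{closure} of $B$.

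Start with $F_0=F$ and $B_{-1}=\emptyset$. If $t=1$, put $B_j=\emptyset$. If $t=2$, let $B_j$ be a closure of the union of $B_{j-1}$ with the set of vertices of degree more than $\sqrt\eps n$ in $F_j$. Let $F_{j+1}$ consist of the atoms obstructed by the set of atoms of $F_j$ that miss $B_j$. By induction and (T3),
\[
|F_j|\le\eps n^tD^{-j/2}\qquad\text{and}\qquad|B_j|\le(3^{j+2}-3)\sqrt\eps n.
\]
In particular $F_q=\emptyset$. Put $B(F)=B_q$, and call an atom $j$-good if it misses $B_j$ and is not in $F_j$. Then (i) and (ii) are clear. For (iii), fewer than $cD/8$ blocks through $e$ meet $B_j$, and fewer than $cD/8$ of the rest contain another atom of $F_j$.
\end{proof}

We now process blocks of $\cV$ one at a time, each at most once. We maintain a set $E\subseteq J$ and an $E$-closed family $\cW$, starting with $\emptyset$ and $\cW_0$. Each step will add at most $M$ atoms to $E$ and keep at least half of the measure of $\cW$. Since $|\cV|\le\xi n^t$, Lemma~\ref{lem:half} will always apply. Certain atoms will be declared \emph{used}, and we abort if some atom lies in more than $cD/8$ blocks of $G$ that contain another atom which is used.

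At the start of a step, let $F$ be given by Lemma~\ref{lem:half}. If every unprocessed block of $\cV$ meets $B(F)$, we stop and put $B=B(F)$. Otherwise, pick an unprocessed $K'\in\cV$ that misses $B(F)$, and grow a tree from it as follows.

The atoms of $K'$ form level $0$. For $i=1,\dots,q$, and for each atom $e$ of level $i-1$ in turn, choose a block of $H$ through $e$, said to have \emph{depth} $i$, and put its other atoms into level $i$. We require these atoms to be $(q-i)$-good, unused and new to the tree. We also require them to lie in $Y$ if $i<q$, and in $J$ if $i=q$. By (ii), (iii) and (T1), there are at least $cD-cD/4-cD/8-O(\log n)\ge cD/2$ choices. We pick one uniformly at random.

Let $I(K')$ be the union of levels $1,\dots,q-1$, and let $L(K')$ be level $q$. The blocks of odd depth decompose $\sh{K'}\cup I(K')$, and those of even depth decompose $I(K')\cup L(K')$. In particular $L=L(K')$ is divisible. By (i), Lemma~\ref{lem:half} gives $\PP(\cW_L)\ge\PP(\cW)/2$. Replace $\cW$ by $\cW_L$ and $E$ by $E\cup L$, and declare the atoms of $I(K')\cup L$ used.

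We check that the process is unlikely to abort. For an atom $f$ to be in level $i\ge1$ of the tree of $K'$, there must be a branch $K',e_0,K_1,e_1,\dots,K_i,e_i=f$, in which consecutive terms are incident, $K_1,\dots,K_i\in G$ and $e_1\in\binom Ut\setminus E_0$. Given the earlier steps, each possible branch occurs with probability at most $(2/(cD))^i$. Counting backwards from $f$, by (T1) and (b) there are at most $(2hD)^{i-1}\cdot h\xi D$ possible branches, over all $K'\in\cV$. So the conditional probabilities that $f$ becomes used sum to $O_{c,q}(\xi)$.

Now fix an atom $e$, and count the blocks of $G$ through $e$ that contain another atom which is used. By (T1), each step increases this count by $O(\log n)$, and the conditional expectations of the increments sum to $O_{c,q}(\xi D)$. By (C2) and a union bound, w.o.p.\ we never abort. Fix such an outcome.

By the Chernoff bound, the sets of size more than $2\lambda n^t$ have measure at most $e^{-\lambda n^t/3}<e^{-\xi_0n^t}$. So the final family $\cW$ contains a set $S$ with $|S|\le2\lambda n^t$. By induction on the steps, $S$ is disjoint from all the sets $L(K')$, and its union with any collection of them is $H$-decomposable. Let $A$ be the union of $S$ and all the sets $I(K')\cup L(K')$. Then $|A|\le\delta n^t$.

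Let $\cM\subseteq\cV$ be a packing avoiding $B$, so that all its blocks were processed. Then $A\cup\sh\cM$ is the disjoint union of the $H$-decomposable sets $\sh{K'}\cup I(K')$ for $K'\in\cM$, the sets $I(K')\cup L(K')$ for processed $K'\notin\cM$, and $S\cup\bigcup_{K'\in\cM}L(K')$.
\end{proof}

\subsection{A dense model}\label{sub:model}

The following is a form of the sparse regularity lemma. As in the work of Scott~\cite{Sco}, a suitable choice of energy function removes the need for any upper-uniformity assumption.

\begin{lem}\label{lem:model}
Fix $\tau,\eps'>0$, let $J$ be a set of atoms, and let $H\subseteq G[J]$. There are a simple set $\Gamma$ of blocks inside $J$ and a weighting $w$ supported on $H$ such that $|H\setminus\Gamma|\le\tau pn^k$ and
\[
\Big|\sum_K\big(1_\Gamma(K)-w(K)\big)\prod_{e\in\sh K}z_e\Big|\le\eps'n^k
\]
for all complex numbers $z_e$ with $|z_e|\le1$.
\end{lem}
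\begin{proof}
Expectations are over a uniformly random block. Let $\nu=1_H/p$, so that $\E\nu=O(1)$ by (T1). For a colouring $\chi$ of the atoms, let $\nu_\chi$ be the average of $\nu$ on each cell. Put $\Gamma=\{\nu_\chi\ge\tau\}$ and $w=1_\Gamma\nu/\nu_\chi$. Then $|H\setminus\Gamma|\le\tau pn^k$ and $\E w\le1$. We start with the colouring that distinguishes $J$ from its complement and only refine it, so the blocks of $\Gamma$ are always inside $J$.

Suppose that some $z$ violates the required bound. Round each $z_e$, with error at most $\eps'/(4h)$, to one of boundedly many points of the unit disc. Refine $\chi$ by the rounded values to obtain $\chi'$, and put $r=\nu_{\chi'}/\nu_\chi$ (with $r=1$ where $\nu_\chi=0$). The rounded product is constant on the cells of $\chi'$, so $\E[1_\Gamma|1-r|]\ge\eps'/2$. Since $r$ has mean $1$ on each cell of $\chi$,
\[
\E\sqrt{\nu_\chi}-\E\sqrt{\nu_{\chi'}}=\tfrac12\E\big[\sqrt{\nu_\chi}(1-\sqrt r)^2\big]\ge\frac{\sqrt\tau}2\cdot\frac{(\E[1_\Gamma|1-r|])^2}{\E(1+\sqrt r)^2}\ge\frac{\sqrt\tau\,\eps'^2}{32},
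\]
using the Cauchy--Schwarz inequality. But $0\le\E\sqrt{\nu_\chi}\le\sqrt{\E\nu}$. So the refinement ends after boundedly many rounds, with boundedly many colours.
\end{proof}

To apply this to families of sets, we replace the numbers $z_e$ by matrices. This is an easy multilinear case of von Neumann's inequality. We identify functions on the subsets of $J$ with vectors in $(\mathbb C^2)^{\otimes J}$.

\begin{lem}\label{lem:operator}
Let $c_K$ be numbers indexed by blocks inside $J$, and suppose that $|\sum_Kc_K\prod_{e\in\sh K}z_e|\le m$ whenever all $|z_e|\le1$. Let $N$ be a $2\times2$ matrix with one entry $1$ and three entries $0$. Let $N_K$ act as $N$ on the factors indexed by $\sh K$, and as the identity on the others. Then $\|\sum_Kc_KN_K\|\le m$.
\end{lem}
\begin{proof}
The matrix $N$ is the average of two signed permutation matrices. For each $e\in J$, independently choose one of the two to act on the factor $e$, and call the resulting operator $O_e$. Then $\sum_Kc_KN_K=\E\sum_Kc_K\prod_{e\in\sh K}O_e$. For each outcome, the $O_e$ are commuting unitary operators, so they are diagonal in a common orthonormal basis. The diagonal entries of $\sum_Kc_K\prod_{e\in\sh K}O_e$ are then values of the given polynomial at points with all $|z_e|=1$. So this operator has norm at most $m$, and hence so does its expectation.
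\end{proof}

\subsection{Closed families are nearly invariant}\label{sub:closed}

For a nonempty family $\cW$ of subsets of $J$ and a block $K$ inside $J$, define the \emph{influence}
\[
\operatorname{Inf}(K)=\frac1{\PP(\cW)}\sum_{T\subseteq J\setminus\sh K}\PP(T)\,\big|1_\cW(T)-1_\cW(T\cup\sh K)\big|.
\]
It is normalised by the measure of $\cW$, which may be exponentially small.

\begin{lem}\label{lem:influence}
Let $\Gamma$ be as in Lemma~\ref{lem:model}, let $\lambda\le1/2$, and let $\cW$ be $E$-closed with $\PP(\cW)\ge e^{-\xi_0n^t}$. Then
\[
\sum_{K\in\Gamma[J\setminus E]}\operatorname{Inf}(K)\le4\lambda^{-h}\big(\eps'+\sqrt{\xi_0}\big)n^k.
\]
\end{lem}
\begin{proof}
Let $\pi$ be $\PP$ conditioned on $\cW$, and put $s=((1-\lambda)/\lambda)^h$, so that $1\le s\le\lambda^{-h}$. Let $a(K)$, $a'(K)$ and $b(K)$ be the sums of $\PP(T)/\PP(\cW)$ over those $T\subseteq J\setminus\sh K$ for which $T\in\cW$, for which $T\cup\sh K\in\cW$, and for which both hold, respectively. Then
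\[
\operatorname{Inf}(K)=2\big(a(K)-b(K)\big)+\big(a'(K)-a(K)\big).
\]

For the first term, consider the unit vector $\psi=\sqrt\pi$. We have
\[
a(K)=\sum_{T\subseteq J\setminus\sh K}\psi(T)^2,\qquad b(K)=\sqrt s\sum_{T\subseteq J\setminus\sh K}\psi(T)\psi(T\cup\sh K).
\]
Both sums have the form $\psi^{\mathsf T}N_K\psi$, for matrices $N$ as in Lemma~\ref{lem:operator}. Put $c_K=1_\Gamma(K)-w(K)$ for blocks inside $J\setminus E$, and $c_K=0$ otherwise. Setting $z_e=0$ outside $J\setminus E$ in Lemma~\ref{lem:model} shows that Lemma~\ref{lem:operator} applies with $m=\eps'n^k$. Since $\cW$ is $E$-closed, $a(K)=b(K)$ for every $K\in H[J\setminus E]$. Hence
\[
\sum_{K\in\Gamma[J\setminus E]}\big(a(K)-b(K)\big)=\sum_Kc_K\big(a(K)-b(K)\big)\le(1+\sqrt s)\eps'n^k.
\]

For the second term, let $S\sim\pi$. Then $a(K)=\pi(S\cap\sh K=\emptyset)$ and $a'(K)=s\,\pi(\sh K\subseteq S)$. With $\PP$ in place of $\pi$, both expressions would equal $(1-\lambda)^h$. So $|a'(K)-a(K)|\le2s\,d_K$, where $d_K$ is the total variation distance between the marginals of $\pi$ and $\PP$ on $\sh K$.

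The relative entropy of $\pi$ with respect to $\PP$ is $\log(1/\PP(\cW))\le\xi_0n^t$. Each atom lies in at most $n^{k-t}$ blocks. So by Shearer's inequality for relative entropy with respect to a product measure, the relative entropies of these marginals sum to at most $\xi_0n^k$. Pinsker's inequality and the Cauchy--Schwarz inequality now give $\sum_Kd_K\le\sqrt{\xi_0}\,n^k$, which completes the proof.
\end{proof}

Finally, we apply the Dirac threshold to the blocks of small influence.

\begin{proof}[Proof of Lemma~\ref{lem:half}]
Let $Q$ be given by Lemma~\ref{lem:dense} for $\gamma$, $M$ and $\eta=1/2$. We assume $\eps$ is so small that the bounds on $F$ in Lemma~\ref{lem:half} imply those in Lemma~\ref{lem:dense}. Put
\[
\ell=(Q+2M)^2,\qquad\lambda=\min\{\eps,1/(10\ell)\},\qquad\iota=\lambda^\ell/(10\ell).
\]
Take $\tau$ small in terms of $\beta$, $\gamma$ and $\eps$. Then take $\eps'$ and $\xi_0$ so small that $\xi_0\le\tau\lambda^2$ and the bound in Lemma~\ref{lem:influence} is at most $\iota\tau n^k$. Let $\Gamma$ be given by Lemma~\ref{lem:model}, and put
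\[
\Gamma'=\{K\in\Gamma[J\setminus E]:\operatorname{Inf}(K)\le\iota\}.
\]
Then $|\Gamma\setminus\Gamma'|\le\tau n^k+|E|n^{k-t}\le2\tau n^k$.

As before, let $S\sim\pi$, where $\pi$ is $\PP$ conditioned on $\cW$. Let $F$ be the set of atoms $e\in J$ that have degree less than $(\sigma+\gamma/4)\binom{|U|}{k-t}$ in $\Gamma'$, or that satisfy $\pi(e\in S)>2\lambda$. Note that $E\subseteq F$. By Lemma~\ref{lem:inherit} and the bound on $|\Gamma\setminus\Gamma'|$, there are $O_{\beta,\gamma}(\tau n^t)$ atoms of the first kind. For each atom of the second kind, the marginal of $\pi$ has relative entropy at least $\lambda^2$ by Pinsker's inequality, so there are at most $\xi_0n^t/\lambda^2\le\tau n^t$ of these. Thus $|F|\le\eps n^t$.

Let $L$ be as in the statement. By Lemma~\ref{lem:dense} there is $A\subseteq J\setminus(F\cup L)$ with $|A\cup L|\le\ell$ such that $A$ and $A\cup L$ are both $\Gamma'$-decomposable. With probability at least $1-2\lambda\ell\ge4/5$, the set $S$ is disjoint from $A\cup L$. In that case we can pass from $S$ to $S\cup L$ in at most $2\ell$ moves: add the blocks of a fixed decomposition of $A\cup L$ one by one, and then remove the blocks of a fixed decomposition of $A$.

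Each move is between $T=S\cup C$ and $T\cup\sh K$, where $C\subseteq A\cup L$ and $K\in\Gamma'$ do not depend on $S$. The map $S\mapsto T$ is injective, and $\PP(S)\le\lambda^{-\ell}\PP(T)$. So the probability that $S$ misses $A\cup L$ and that this move changes membership of $\cW$ is at most $\lambda^{-\ell}\operatorname{Inf}(K)\le1/(10\ell)$. It follows that $\pi(\cW_L)\ge4/5-1/5>1/2$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

We have shown that the Dirac threshold $\sigma_k$ remains valid inside $\Hk(n,p)$ for $p\ge n^{2-k+\gamma}$. Removing a Steiner system lowers each pair-degree by one. So in this range, for admissible $n$, repeated use of Theorem~\ref{thm:main} shows that a.a.s.\ $\Hk(n,p)$ contains at least $(1-\sigma_k-o(1))p\binom{n-2}{k-2}$ edge-disjoint Steiner systems. This is the right order of magnitude.

We expect Theorem~\ref{thm:main} to hold for $p\ge Cn^{2-k}\log n$, which would imply Conjecture~\ref{conj}. Lemma~\ref{lem:influence} makes no use of the polynomial size of $D$. The main obstacle is the trees: if $D=n^{o(1)}$ then they have unboundedly many leaves, and Lemma~\ref{lem:half} no longer applies.

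It would also be very interesting to treat Steiner systems $S(t,k,n)$ with $t\ge3$. The arguments of Sections~\ref{sub:model} and~\ref{sub:closed} depend little on $t$. However, the exceptional vertices in Lemma~\ref{lem:absorb} would become exceptional $(t-1)$-sets, and these cannot be avoided just by passing to a subset of the vertices.

Finally, Definition~\ref{def:sigma} allows shadows that are nearly complete rather than complete, and we used this freedom in Lemma~\ref{lem:dense}. We do not know whether restricting to complete shadows gives the same threshold. If it does, then $\sigma_k$ is also the best possible constant in the second statement of Theorem~\ref{thm:main}.

\end{document}
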